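\documentclass[11pt]{amsart}
\usepackage{amsfonts, amsthm, amssymb}
\title[The closing lemma on noncompact surfaces]{The $C^r$ closing lemma for area-preserving diffeomorphisms of noncompact surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmp}{Theorem 1.1$'$}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\begin{abstract}
Suppose $r>1$. We construct a smooth area-preserving diffeomorphism of a noncompact connected surface with a recurrent point near which no periodic point can be created by a perturbation that is small in the Whitney $C^r$ topology. The construction also gives symplectic examples in every even dimension. Thus the exponent in the $C^1$ closing lemma of Pugh and Robinson is optimal, and the smooth closing lemma for area-preserving maps of closed surfaces does not extend to open surfaces. We also show that it does extend to open surfaces of genus zero and finite area.
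\end{abstract}

\maketitle

\section{Introduction}

This article concerns the creation of periodic orbits by small perturbations on noncompact manifolds. Suppose $f$ is a $C^\infty$ diffeomorphism of a manifold $M$ and $p$ is a recurrent point of $f$, that is, a limit of a subsequence of $f^n(p)$, $n\to+\infty$. We say that the \emph{$C^r$ closing lemma} holds at $p$ if every $C^r$ neighborhood of $f$ contains a diffeomorphism with a periodic point in any prescribed neighborhood of $p$. Spaces of maps carry the Whitney topology. If $f$ preserves an area form or a symplectic form, the perturbation is asked to preserve it too.

C.~Pugh \cite{Pu} proved the $C^1$ closing lemma. Pugh and C.~Robinson \cite{PR} proved it for symplectic and for volume-preserving diffeomorphisms, and their theorem applies to recurrent points on noncompact manifolds. The question for $r>1$ goes back to these papers; for compact $M$ it is the tenth problem of S.~Smale \cite{Sm}.

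For area-preserving maps of compact surfaces the answer is positive. M.~Asaoka and K.~Irie \cite{AI} proved the $C^\infty$ closing lemma for Hamiltonian diffeomorphisms of closed surfaces. D.~Cristofaro-Gardiner, R.~Prasad and B.~Zhang \cite{CPZ}, and O.~Edtmair and M.~Hutchings \cite{EH}, extended it to general area-preserving diffeomorphisms, and A.~Pirnapasov and Prasad \cite{PP} treated compact surfaces with boundary. The classical negative results concern vector fields. C.~Gutierrez \cite{Gu} found a flow on the punctured torus for which the $C^2$ closing lemma fails, and M.~Herman \cite{He} found Hamiltonian flows on tori for which it fails when $r$ is large. We know of no earlier counterexample among area-preserving diffeomorphisms of surfaces.

We show that in the noncompact case the conservative closing lemma fails as soon as $r>1$.

\begin{theorem}\label{main}
Suppose $d\ge1$ and $0<\alpha<1$. There exist a noncompact connected symplectic $2d$-manifold $M$ without boundary, a $C^\infty$ symplectomorphism $f$ of $M$ and a point $p\in M$ such that
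\begin{itemize}
\item[(1)] $p$ is recurrent for both $f$ and $f^{-1}$,
\item[(2)] there are a neighborhood $O$ of $p$ and a Whitney $C^{1,\alpha}$ neighborhood $\mathcal U$ of $f$ such that no $g\in\mathcal U$ has a periodic point in $O$.
\end{itemize}
\end{theorem}

The maps $g$ in (2) are not required to be symplectic.

\begin{corollary}\label{cor}
Suppose $1\le r\le\infty$. The $C^r$ closing lemma holds at every recurrent point of every smooth area-preserving diffeomorphism of every noncompact surface if and only if $r=1$. The same is true for symplectomorphisms in each even dimension.
\end{corollary}

Our examples have infinite volume, and orbits which leave a certain region run off to infinity. The next statement is a short consequence of a quantitative theorem in \cite{EH}. It shows that in genus zero a counterexample must have infinite area.

\begin{theorem}\label{finite}
Suppose $S$ is a noncompact connected surface of genus zero without boundary, $\omega$ is an area form of finite total area, and $f$ is a smooth diffeomorphism with $f^*\omega=\omega$. For every nonempty open set $O\subset S$ there are Hamiltonian diffeomorphisms $\phi$, supported in a fixed compact subset of $O$ and arbitrarily $C^\infty$-close to $\id$, such that $f\phi$ has a periodic point in $O$.
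\end{theorem}

The manifold in Theorem \ref{main} is produced by the construction and is not prescribed. We do not decide the case of the plane with its standard area, and the theorem does not address Smale's compact problem.

The recurrent orbit is built like an odometer. To complete one cycle of level $k+1$, an orbit must complete $m$ cycles of level $k$, at $m$ different positions and in a fixed order. A perturbation causes an error in each cycle of level $k$. If this error is large, the orbit misses a narrow gate and escapes. If it is small, the $m$ errors cancel to high order, because half of the cycles are run with reversed sign. The errors are therefore never able to disturb the order, and the odometer cannot be made to repeat. A diffeomorphism cannot cut a gate sharply, so orbits near the edge of a gate are displaced by large amounts. We arrange that these displacements all lie in one cone and do not affect the order either.

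Letting unwanted orbits escape to infinity is an idea which appears for flows in \cite{Gu}. The signs are those of Prouhet's classical identity, and they are used like the pulses in a spin echo. The passage from a partially defined map to a manifold is the enveloping construction of \cite{Ab}, and the trapping argument is of the kind used in \cite{Co}.

In Section 2 we prepare the local maps. In Section 3 we assemble them into a partially defined symplectomorphism, which we call the model. Section 4 proves Theorem \ref{main} for the model, and Section 5 transfers the result to a manifold. Theorem \ref{finite} is proved in Section 6.

\section{Shears, finite differences and charts}

\subsection{Notations}
Throughout Sections 2--5 we fix $d$ and $\alpha$. Points of $\R^{2d}$ are written $z=(x,y)$ with $x,y\in\R^d$, and $\omega_0=\sum dx_i\wedge dy_i$. We use the maximum norm and set $Q(t)=\{|z|\le t\}$. Inequalities between vectors are meant entrywise, and a real number in such an inequality stands for the vector with all entries equal to it. A function of one variable is applied to a vector entrywise. A \emph{cubic} is a polynomial of degree at most $3$.

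A \emph{partial map} $G$ is a map defined on a subset $\dom G$, with image $\ran G$. Partial maps are composed on the largest possible domain.

We write $\|\cdot\|_{1,\alpha}$ for the $C^{1,\alpha}$ norm. Suppose $u,v:Q\to Q'$ are maps between cubes of side at most $2$, with $\|u\|_{1,\alpha},\|v\|_{1,\alpha}\le C$. The chain rule and the formula $\Psi\circ u-\Psi\circ v=\int_0^1D\Psi(v+t(u-v))(u-v)\,dt$ give
\begin{equation}\label{comp}
\|(\Psi+R)\circ u-\Psi\circ v\|_{1,\alpha}\le C'\big(\|\Psi\|_{C^3}\|u-v\|_{1,\alpha}+\|R\|_{1,\alpha}\big)
\end{equation}
for maps $\Psi,R$ on $Q'$, where $C'$ depends only on $C$ and $d$.

\subsection{Shears}
Fix a smooth function $a:(-1,1)\to[0,\infty)$ such that $a=0$ on $[-\frac12,\frac12]$ and $a(t)\to\infty$ as $|t|\to1$. Consider the symplectic partial maps
\[
A(x,y)=(x,y+a(x))\quad(|x|<1),\qquad B(x,y)=(x+a(y),y)\quad(|y|<1).
\]
For $j\ge0$ we set
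\[
\begin{array}{lll}
G_j=BA,\quad&\Sigma_j=\{|x|<1\}\quad&\text{if $j$ is even},\\[1mm]
G_j=AB,&\Sigma_j=\{|y|<1\}&\text{if $j$ is odd},
\end{array}
\]
and $\Sigma_j^-=\Sigma_j\cap\{z\le1\}$, $\Sigma_j^+=\Sigma_j\cap\{z\ge-1\}$.

\begin{lemma}\label{shear}
Each $G_j$ is a symplectomorphism between open subsets of $\R^{2d}$, and
\begin{itemize}
\item[(i)] $\dom G_j\subset\Sigma_j^-$ and $\ran G_j\subset\Sigma_{j+1}^+$,
\item[(ii)] $G_j(z)\ge z$ on $\dom G_j$, and $G_j=\id$ on $Q(\frac12)$,
\item[(iii)] the graph of $G_j$ is closed in $\R^{2d}\times\R^{2d}$.
\end{itemize}
\end{lemma}

\begin{proof}
By symmetry we may assume that $j$ is even. Then $(x',y')=G_j(x,y)$ means
\[ |x|<1,\qquad |y'|<1,\qquad y'=y+a(x),\qquad x'=x+a(y'). \]
Since $a\ge0$, this gives (i) and (ii). Along a bounded sequence in the graph, $a(x)$ and $a(y')$ are bounded. Hence $|x|$ and $|y'|$ stay away from $1$, and (iii) follows.
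\end{proof}

\subsection{Finite differences}
Let $q$ be the dimension of the space of real cubics on $\R^{2d}$, and let $m=32q$.

\begin{lemma}\label{points}
There exist $P_1,\dots,P_m\in Q(\frac12)$ and $\sigma_1,\dots,\sigma_m\in\{\pm1\}$ such that
\begin{itemize}
\item[(i)] for $i\ne j$, the $x_1$- and $y_1$-coordinates of $P_i-P_j$ are nonzero and have opposite signs,
\item[(ii)] $\sum_j\sigma_j\pi(P_j)=0$ for every cubic $\pi$,
\item[(iii)] $\sigma_j=1$ for $j\le2q$, and no nonzero cubic vanishes on $\{P_1,P_3,\dots,P_{2q-1}\}$ or on $\{P_2,P_4,\dots,P_{2q}\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $v$ be the vector with $x_1=1$, $y_1=-1$ and all other coordinates $0$. The points $v,2v,\dots,2qv$ satisfy (i). Condition (i) is open and the condition on cubics in (iii) is dense, so a small perturbation gives $P_1,\dots,P_{2q}$ satisfying both.

Take $\ell$ large and consider the points $P_j+s\ell v$, where $j\le2q$ and $0\le s\le15$. They satisfy (i). Give such a point the sign $(-1)^{b(s)}$, where $b(s)$ is the sum of the binary digits of $s$. If $\tau$ denotes translation by $\ell v$, then
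\[ \sum_{s}(-1)^{b(s)}\tau^s=(1-\tau)(1-\tau^2)(1-\tau^4)(1-\tau^8), \]
and this operator annihilates cubics. This proves (ii). A homothety brings all the points into $Q(\frac12)$.
\end{proof}

\subsection{Charts}
We use a constant $L\ge1$ and a small parameter $\kappa>0$, both to be fixed in Section 4. Set
\[ \gamma=\kappa^{5/4},\qquad\delta=\kappa^{5/2},\qquad\eta=\kappa^4,\qquad p_j=\kappa P_j. \]
We always take $\kappa$ small in terms of $L$, so that $L\delta\ll\gamma\ll\kappa$.

Fix an area-preserving diffeomorphism $\theta_0$ of $\R^2$ which equals $-\id$ on $[-1,1]^2$ and $\id$ outside $[-2,2]^2$; a rotation by an angle depending on the radius will do. If $\sigma_j=-1$, let $\theta_j$ act by $\zeta\mapsto L\theta_0(\zeta/L)$ in each coordinate plane $(x_i,y_i)$. If $\sigma_j=1$, let $\theta_j=\id$. The Lipschitz constants of $\theta_j^{\pm1}$ do not depend on $L$.

Choose a smooth odd nondecreasing function $\chi$ with $\chi(t)=0$ for $|t|\le3\gamma$ and $\chi(t)=t$ for $|t|\ge4\gamma$. Let
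\[ \beta_j(x,y)=(x,y+\chi(x))\quad(j\text{ odd}),\qquad \beta_j(x,y)=(x+\chi(y),y)\quad(j\text{ even}). \]
For $1\le j\le m$ we define a diffeomorphism of $\R^{2d}$ by
\[ \iota_j(z)=p_j+\beta_j\big(\delta\,\theta_j(z)\big). \]
It satisfies $\iota_j^*\omega_0=\delta^2\omega_0$.

\begin{lemma}\label{chart}
For small $\kappa$ the following hold.
\begin{itemize}
\item[(i)] $\iota_j(z)=p_j+\delta\sigma_jz$ for $z\in Q(L)$.
\item[(ii)] $\iota_j^{-1}(w)=\theta_j^{-1}\big((w-p_j)/\delta\big)$ for $w\in p_j+Q(2\gamma)$.
\item[(iii)] $\iota_j(\Sigma_j^+)\subset\{w\ge p_j-2L\delta\}$ and $\iota_j(\Sigma_j^-)\subset\{w\le p_j+2L\delta\}$.
\item[(iv)] The sets $\iota_j(\Sigma_j)$, $1\le j\le m$, are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
Statements (i) and (ii) hold because $\beta_j=\id$ on $Q(3\gamma)$.

For the rest we may assume that $j$ is odd. Suppose $z\in\Sigma_j$ and $(x,y)=\delta\theta_j(z)$. In each coordinate plane, $\theta_j$ preserves $[-2L,2L]^2$ and fixes its complement pointwise. Hence $|y|\le2L\delta$. If $z\in\Sigma_j^+$, then also $x\ge-2L\delta$, so $\chi(x)\ge0$. This gives the first inclusion in (iii), and the second is symmetric.

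Since $|\chi(t)-t|\le4\gamma$, the function $x_1-y_1$ differs on $\iota_j(\Sigma_j)$ from its value at $p_j$ by at most $5\gamma$. By Lemma \ref{points}\,(i), its values at distinct points $p_j$ differ by at least a fixed multiple of $\kappa$. This proves (iv).
\end{proof}

\section{The model and its perturbations}

\subsection{The model}
For each $k\ge0$ take two copies $E_k$ and $S_k$ of $\R^{2d}$, each with the form $\delta^{2k}\omega_0$, and identify $E_0=S_0$. We call these copies the \emph{stations of level $k$}, and we denote the disjoint union of all stations by $U$. For $k\ge0$ we define partial maps, called \emph{gates}:
\[
\begin{array}{lll}
\Gamma_{k,0}=\iota_1G_0&\text{from $E_{k+1}$ to $E_k$},&\\[1mm]
\Gamma_{k,j}=\iota_{j+1}G_j\iota_j^{-1}\quad&\text{from $S_k$ to $E_k$}&(1\le j<m),\\[1mm]
\Gamma_{k,m}=G_m\iota_m^{-1}&\text{from $S_k$ to $S_{k+1}$}.&
\end{array}
\]
Each gate is symplectic and has closed graph. By Lemmas \ref{shear}\,(i) and \ref{chart}\,(iv), the domains of the gates are pairwise disjoint, and so are their images. Together they form a symplectomorphism $F$ between two open subsets of $U$.

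Let $N(t)\subset U$ be the union of the cubes $Q(t)$ of all stations. In each station we have $\dom F\subset\{z\le1\}$ and $\ran F\subset\{z\ge-1\}$, by Lemmas \ref{shear}\,(i) and \ref{chart}\,(iii). Therefore
\begin{equation}\label{core}
\dom F\cap\ran F\subset N(1).
\end{equation}

\subsection{Passages}
An \emph{$\e$-perturbation} is a map $h:U\to U$ which sends each station $V$ to itself and whose restriction $h_V$ satisfies $\|h_V-\id\|_{1,\alpha}\le\e$ in the coordinates of $V$. We study the partial map $Fh$.

\begin{defi}
For $k\ge1$, a \emph{passage of level $k$} is an orbit segment $w_0,\dots,w_n$ of $Fh$ such that $w_0\in E_k$, $w_n\in S_k$ and all intermediate points have level less than $k$. A passage of level $0$ is a single point $w_0=w_n$ of $E_0$. The \emph{input} of a passage is $w_0$ and its \emph{output} is $h(w_n)$; both are regarded as points of $\R^{2d}$. A passage with input $u$ and output $u'$ is \emph{central} if $u\ge-\kappa$ and $u'\le\kappa$.
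\end{defi}

For $k\ge1$, an orbit which starts in $E_k$ goes down to level $k-1$, and it can come back to level $k$ only in $S_k$. Consequently, for every $k\ge0$, a passage of level $k+1$ begins with the gate $\Gamma_{k,0}$, continues with passages of level $k$ joined by gates $\Gamma_{k,j}$, $1\le j<m$, and ends with $\Gamma_{k,m}$.

When the gates are used in their natural order, the output is given by the partial maps $\Phi_k$ of $\R^{2d}$ defined by $\Phi_0=h_{E_0}$ and
\begin{equation}\label{Phi}
\Phi_{k+1}=h_{S_{k+1}}\,G_m\,T_m\,G_{m-1}\cdots G_1\,T_1\,G_0\,h_{E_{k+1}},
\qquad T_j=\iota_j^{-1}\Phi_k\,\iota_j.
\end{equation}

\subsection{The recurrent point}
Let $p=p_2/(1-\delta)$, regarded as a point of $E_0$.

\begin{lemma}\label{rec}
The full $F$-orbit of $p$ is defined, and $p$ is recurrent for $F$ and for $F^{-1}$.
\end{lemma}

\begin{proof}
Take $h=\id$. Each $\iota_j$ maps $Q(\frac12)$ into itself, and each $G_j$ is the identity there. By induction on $k$, every $u\in Q(\frac12)$ is both the input and the output of a passage of level $k$. For $k\ge1$ this passage consists of the passages of level $k-1$ with inputs $\iota_1(u),\dots,\iota_m(u)$, in this order. In particular it contains the point $\iota_2^k(u)$ of $E_0$.

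On $Q(\frac12)$ the map $\iota_2$ is a contraction with fixed point $p$. The passage of level $k+1$ with input $p$ contains, in this order, the points
\[ \iota_2^k\iota_1(p),\qquad \iota_2^k\iota_2(p)=p,\qquad \iota_2^k\iota_3(p) \]
of $E_0$. The first and the third are different from $p$, and they tend to $p$ as $k\to\infty$.
\end{proof}

\section{Proof of Theorem 1.1 for the model}

\begin{thmp}
The numbers $L$, $\kappa$ and $\e>0$ can be chosen so that $Fh$ has no periodic point for any $\e$-perturbation $h$.
\end{thmp}

We introduce one more constant $\Lambda\ge1$, and consider the following statement for a given $\e$-perturbation $h$.

\medskip
\noindent$(\ast_k)$ \ Suppose there is a central passage of level $k$, with input $u$ and output $u'$. Then
\begin{itemize}
\item[(a)] $u'=\Phi_k(u)$ and $u'\ge u-\gamma$,
\item[(b)] $\Phi_k$ is defined on $Q(3\kappa)$, and on this cube $\Phi_k=\Psi+R$, where $\|\Psi\|_{C^4}\le\Lambda$ and $\|R\|_{1,\alpha}\le\eta$.
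\end{itemize}
\medskip

Part (a) forces the gates to be used in order.

\begin{lemma}\label{order}
Suppose $\kappa$ is small and $(\ast_k)$ holds. If a passage of level $k$ is preceded by the gate $\Gamma_{k,j-1}$ and followed by the gate $\Gamma_{k,i}$, where $1\le i,j\le m$, then it is central, $i=j$, and its input and output lie in $p_j+Q(2\gamma)$.
\end{lemma}

\begin{proof}
The input $u$ lies in $\iota_j(\Sigma_j^+)$ and the output $u'$ lies in $\iota_i(\Sigma_i^-)$. By Lemma \ref{chart}\,(iii),
\[ u\ge p_j-2L\delta\ge-\kappa,\qquad u'\le p_i+2L\delta\le\kappa. \]
Thus the passage is central, and (a) gives
\[ p_j-2L\delta-\gamma\le u-\gamma\le u'\le p_i+2L\delta. \]
If $i\ne j$, then some coordinate of $p_j-p_i$ is at least a fixed positive multiple of $\kappa$, by Lemma \ref{points}\,(i). This is impossible because $\gamma\ll\kappa$. Hence $i=j$, and the same inequalities locate $u$ and $u'$.
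\end{proof}

\begin{lemma}\label{induction}
The numbers $L,\Lambda,\kappa,\e$ can be chosen, in this order, so that $(\ast_k)$ holds for all $k$ and all $\e$-perturbations.
\end{lemma}

\begin{proof}
The letters $C,C_1,C_2$ denote constants which depend only on $d$, $\alpha$, $a$, $\theta_0$ and the points $P_j$. In particular they are independent of $k,h,L,\Lambda,\kappa,\e$. We will take $L=2C_1+3$ and $\Lambda=C_2\ge1$, where $C_1$ and $C_2$ appear in Steps 2 and 4. The parameter $\kappa$ is small in terms of all these constants, and $\e\le\eta$ is small in terms of $\kappa$.

The statement $(\ast_0)$ holds with $\Psi=\id$. Assume $(\ast_k)$, and consider a central passage of level $k+1$ with input $z$ and output $z'$. By Lemma \ref{order} it uses the gates $\Gamma_{k,0},\Gamma_{k,1},\dots,\Gamma_{k,m}$ in this order, and contains exactly $m$ passages of level $k$. These are central, so (a) and (b) apply to them. Their inputs $u_j$ and outputs $u_j'$ satisfy
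\[ u_j'=\Phi_k(u_j),\qquad u_j,u_j'\in p_j+Q(2\gamma). \]
In particular $z'=\Phi_{k+1}(z)$. For $1\le j\le m$ we put
\[ z_j=\iota_j^{-1}(u_j)\in\Sigma_j^+,\qquad z_j'=\iota_j^{-1}(u_j')\in\Sigma_j^-, \]
and we put $z_0'=h_{E_{k+1}}(z)$ and $z_{m+1}=G_m(z_m')$. Then
\[ z_j'=T_j(z_j),\qquad z_{j+1}=G_j(z_j'),\qquad z'=h_{S_{k+1}}(z_{m+1}). \]

\smallskip
\emph{Step 1. The error of level $k$ is small.}
Let $e=\Phi_k-\id$ on $Q(3\kappa)$, and let $\pi$ be the cubic Taylor polynomial of $\Psi-\id$ at $0$. By (b), on $Q(3\kappa)$ we have
\begin{equation}\label{taylor}
|e-\pi|\le C\Lambda\kappa^4\le\delta,\qquad |De-D\pi|\le C\Lambda\kappa^3\le\delta/\kappa.
\end{equation}
If $j\le2q$, then $\theta_j=\id$, and Lemma \ref{chart}\,(ii) gives $e(u_j)=\delta(z_j'-z_j)$. Both $z_j$ and $z_j'$ lie in $\Sigma_j$. Therefore the $y$-components of $\pi(u_j)$ are at most $3\delta$ in absolute value when $j$ is odd, and so are the $x$-components when $j$ is even.

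The point $u_j/\kappa$ is within $2\kappa^{1/4}$ of $P_j$. By Lemma \ref{points}\,(iii), evaluation of cubics at the $q$ points $P_j$ of either parity is an invertible linear map. Its inverse remains bounded when the points are moved slightly. Hence the coefficients of the cubic $w\mapsto\pi(\kappa w)$ are bounded by $C\delta$. With \eqref{taylor} we obtain
\begin{equation}\label{small}
|e|\le C\delta,\qquad |De|\le C\delta/\kappa\qquad\text{on }Q(3\kappa).
\end{equation}

\smallskip
\emph{Step 2. The orbit stays where the charts are affine.}
By \eqref{small}, Lemma \ref{chart}\,(ii) and the Lipschitz bound for $\theta_j^{-1}$, there is a constant $C_1$ such that
\[ |e|\le C_1\delta,\qquad |z_j'-z_j|\le C_1\quad(1\le j\le m). \]
Since $z_j\ge-1$ and $z_j'\le1$, it follows that $z_j,z_j'\in Q(C_1+1)$. As $L=2C_1+3$, Lemma \ref{chart}\,(i) gives
\begin{equation}\label{T}
T_j(w)=w+\sigma_j\delta^{-1}e(p_j+\delta\sigma_jw)\qquad(w\in Q(C_1+2)).
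\end{equation}

\smallskip
\emph{Step 3. The errors cancel.}
We add up the displacements along the passage. Each $G_j$ contributes a nonnegative vector, by Lemma \ref{shear}\,(ii). Thus \eqref{T} gives
\[ z'-z\ \ge\ \delta^{-1}\sum_{j=1}^m\sigma_j\,e(p_j+\delta\sigma_jz_j)-2\e. \]
By \eqref{small}, replacing $e(p_j+\delta\sigma_jz_j)$ by $e(p_j)$ changes the sum by at most $C\delta^2/\kappa$. By Lemma \ref{points}\,(ii) we have $\sum\sigma_j\pi(p_j)=0$, so \eqref{taylor} gives $|\sum\sigma_je(p_j)|\le C\Lambda\kappa^4$. Consequently
\[ z'-z\ \ge\ -C\Big(\frac\delta\kappa+\frac{\Lambda\kappa^4}\delta\Big)-2\e\ \ge\ -C\Lambda\kappa^{3/2}\ \ge\ -\gamma. \]
This proves (a) at level $k+1$. Since the passage is central, we also get $z,z'\in Q(2\kappa)$. In particular $z_0',z_{m+1}\in Q(C_1+1)$.

\smallskip
\emph{Step 4. The regularity is reproduced.}
By Lemma \ref{shear}\,(iii), the set of $w\in Q(C_1+1)\cap\dom G_j$ with $G_j(w)\in Q(C_1+1)$ is a compact subset of the open set $\dom G_j$. It contains $z_j'$. Hence there is $\rho\in(0,1)$, depending only on $a$, $d$ and $C_1$, such that $G_j$ is defined on $z_j'+Q(\rho)$ and has $C^4$ norm at most $C$ there.

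On $z_j+Q(1)$, let $R_j$ be the function
\[ w\mapsto\sigma_j\delta^{-1}R(p_j+\delta\sigma_jw) \]
minus its first order Taylor polynomial at $z_j$, and let $\Psi_j=T_j-R_j$. The $\alpha$-H\"older seminorm of $DR_j$ is at most $\delta^\alpha\eta$, so
\[ \|R_j\|_{1,\alpha}\le C\delta^\alpha\eta,\qquad \Psi_j(z_j)=z_j'. \]
By \eqref{small} and \eqref{T} we have $\|\Psi_j\|_{C^1}\le C$. Moreover $\Psi_j$ differs from $\sigma_j\delta^{-1}\Psi(p_j+\delta\sigma_jw)$ by an affine map. Its derivatives of order $i=2,3,4$ are therefore bounded by $\delta^{i-1}\Lambda\le1$. Thus $\|\Psi_j\|_{C^4}\le C$.

Now compare $\Phi_{k+1}$ with
\[ \Psi'=G_m\,\Psi_m\,G_{m-1}\cdots G_1\,\Psi_1\,G_0. \]
The number of factors is fixed, and each factor is $C$-Lipschitz on the cube of radius $\rho$ around the corresponding point of our passage. Every point of $Q(3\kappa)$ is within $5\kappa$ of $z$. For small $\kappa$, both compositions are therefore defined on $Q(3\kappa)$, and their intermediate points stay within $C\kappa<\rho$ of those of the passage. The chain rule gives $\|\Psi'\|_{C^4}\le C_2=\Lambda$. Repeated use of \eqref{comp} gives
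\[ \|\Phi_{k+1}-\Psi'\|_{1,\alpha}\le C(\delta^\alpha\eta+\e)\le\eta. \]
The last inequality is the only place where $\alpha>0$ is essential. This proves (b) at level $k+1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem 1.1$'$]
Choose the parameters as in Lemma \ref{induction}. Suppose $Fh$ has a periodic orbit, and let $k$ be the highest level which it visits. The orbit uses neither $\Gamma_{k,0}$ nor $\Gamma_{k,m}$. Hence it is a cyclic concatenation of passages of level $k$, joined by gates $\Gamma_{k,j}$ with $1\le j<m$. By Lemma \ref{order}, the index $j$ increases by one from each of these gates to the next. This is impossible along a cycle.
\end{proof}

\section{Proof of Theorem 1.1 for the manifold}

We keep the parameters of Theorem 1.1$'$. On $U\times\Z$ we identify $(w,i)$ with $(F^n(w),i-n)$ whenever $n\in\Z$ and $F^n(w)$ is defined. This is an equivalence relation because $F$ is injective. Let $M$ be the quotient, and define $f:M\to M$ by $f[w,i]=[w,i+1]$. We identify $U$ with the image of $U\times\{0\}$. Then $M=\bigcup_{i\in\Z}f^i(U)$, and for $w\in U$ and $n\in\Z$ we have
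\begin{equation}\label{return}
f^n(w)\in U\iff F^n(w)\text{ is defined},
\end{equation}
in which case $f^n(w)=F^n(w)$.

\begin{lemma}\label{manifold}
The space $M$ is a noncompact connected symplectic manifold, and $f$ is a symplectomorphism. The stations form a locally finite family of open subsets of $M$.
\end{lemma}

\begin{proof}
The sets $U\times\{i\}$ map homeomorphically onto open subsets of $M$, and the transition maps $F^n$ are symplectic. Thus $M$ is second countable and has a symplectic atlas, which $f$ preserves.

To see that $M$ is Hausdorff, it suffices to show that the graph of $F^n$ is closed in $U\times U$ for $n\ge1$. Take a sequence of orbit segments of length $n$ whose endpoints converge in $U$. After passing to a subsequence, all the segments use the same gates. Their intermediate points lie in $N(1)$ by \eqref{core}, so we may assume that these converge as well. The gates have closed graphs, and hence the limit is an orbit segment.

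The gate $\Gamma_{0,1}$ shows that $f^i(E_0)$ meets $f^{i+1}(E_0)$ for every $i$. Every station is joined to $E_0$ by a chain of gates. It follows that $M$ is connected. Since $F$ changes the level by at most one, \eqref{return} shows that each open set $f^i(V)$, where $V$ is a station, meets only finitely many stations. This proves local finiteness. There are infinitely many stations, so $M$ is noncompact.
\end{proof}

In particular, each $N(t)$ is closed in $M$. The next lemma shows that orbits which leave $N(3)$ cannot come back to $N(2)$, even after a perturbation.

\begin{lemma}\label{trap}
There is a closed set $Y\subset M$ such that
\[ Y\cap N(2)=\emptyset,\qquad f(Y)\subset\Int Y,\qquad f(N(3))\subset\Int N(3)\cup\Int Y. \]
\end{lemma}

\begin{proof}
Choose $0<s_0<s_1<\dots<1$, and set
\[ Y_n=f(N(4+s_n))-\Int N(3-s_n),\qquad Y=\bigcup_{n\ge0}f^n(Y_n). \]
Each $Y_n$ is closed and $Y_n\subset\Int Y_{n+1}$. Hence $f(Y)\subset\Int Y$. Also $f(N(3))-\Int N(3)\subset\Int Y_0$, which gives the last assertion.

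We claim that $f^i(Y_n)\cap U=\emptyset$ for $i\ge1$. Otherwise there is $w\in Y_n$ such that both $f^{-1}(w)$ and $f^i(w)$ lie in $U$. By \eqref{return} we then have $w\in\dom F\cap\ran F$. Thus $w\in N(1)$ by \eqref{core}, contrary to the definition of $Y_n$.

The claim shows that $f^n(Y_n)$ misses $f^i(U)$ when $n>i$. Therefore the family $\{f^n(Y_n)\}$ is locally finite, and $Y$ is closed. The claim also shows that $Y\cap U\subset Y_0$, and $Y_0$ misses $N(2)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Statement (1) follows from Lemma \ref{rec}. Let $O=\Int N(2)$, which contains $p$. By Lemma \ref{trap}, every $g$ in some Whitney $C^0$ neighborhood of $f$ satisfies
\begin{equation}\label{gtrap}
g(Y)\subset Y,\qquad g(N(3))\subset N(3)\cup Y.
\end{equation}
The cubes $Q(4)$ of the stations form a locally finite family of compact sets. We can therefore choose a smaller Whitney $C^{1,\alpha}$ neighborhood $\mathcal U$ of $f$ such that, for $g\in\mathcal U$, the map $f^{-1}g$ sends each of these cubes into its station and is as $C^{1,\alpha}$-close to $\id$ there as we wish. Multiplying $f^{-1}g-\id$ by a fixed cut-off function in each station, we obtain an $\e$-perturbation $h$ with $g=fh$ on $N(3)$.

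Suppose $g\in\mathcal U$ has a periodic point in $O$. Its orbit misses $Y$, because $Y$ is forward invariant and disjoint from $O$. By \eqref{gtrap} the whole orbit lies in $N(3)$. For each point $w$ of the orbit, both $h(w)$ and $f(h(w))$ lie in $U$. Hence $g(w)=F(h(w))$ by \eqref{return}. We have found a periodic orbit of $Fh$, which contradicts Theorem 1.1$'$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
The case $r=1$ is the theorem of Pugh and Robinson \cite{PR}. If $r>1$, choose $\alpha\in(0,1)$ with $1+\alpha<r$. The neighborhood $\mathcal U$ of Theorem \ref{main} then contains a Whitney $C^r$ neighborhood of $f$.
\end{proof}

\section{Proof of Theorem 1.2}

We use the quantitative closing lemma for the sphere, due to Edtmair and Hutchings \cite[Section 1]{EH}. Suppose $W$ is an open subset of a surface with an area form, and $H\ge0$ is a smooth time-dependent Hamiltonian with compact support in $(0,1)\times W$. Suppose that $H\ge1$ on $I\times D$, where $I$ is an interval and $D\subset W$ is a disk. Let $\phi_\tau$ be the time-one map of $\tau H$. Their result contains the following statement.

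\begin{quote}
If the surface is a sphere, then for every sufficiently small $\tau_0>0$ there is an integer $n_0$ with the following property. For every area-preserving diffeomorphism $\varphi$ of the sphere there is $\tau\in[0,\tau_0]$ such that $\varphi\phi_\tau$ has a periodic point in $W$ of period at most $n_0$. The integer $n_0$ depends only on $\tau_0$, the length of $I$, the area of $D$ and the total area; the smallness of $\tau_0$ depends only on $I$ and the area of $D$.
\end{quote}

\begin{proof}[\bf Proof of Theorem \ref{finite}]
Choose an open disk $W$ with compact closure in $O$, a Hamiltonian $H$ as above, and a small $\tau_0>0$. Let $n_0$ be the corresponding integer for spheres of total area $\int_S\omega$. Choose a compact connected subsurface $K\subset S$ containing $f^i(W)$ for $0\le i\le n_0$, and a compact connected subsurface $K'$ whose interior contains $K\cup f(K)$.

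Since $S$ has genus zero, each component of $S-K'$ is bounded by a single circle. Replace each component by a disk of the same area, extending $\omega|_{K'}$ smoothly. We obtain a sphere $\widehat S\supset K'$ of total area $\int_S\omega$.

The components of $\widehat S-K$ and of $\widehat S-f(K)$ are disks, with the same areas as the corresponding components in $S$. As $f$ preserves area, the disk bounded by a circle $c\subset\partial K$ has the same area as the disk bounded by $f(c)$. Extend $f$ from a neighborhood of $K$ to a diffeomorphism of $\widehat S$, and apply Moser's theorem \cite{Mo} in each disk, relative to a collar of its boundary. This gives an area-preserving diffeomorphism $\varphi$ of $\widehat S$ with $\varphi=f$ on $K$.

For some $\tau\le\tau_0$, the map $\varphi\phi_\tau$ has a periodic point in $W$ of period at most $n_0$. The map $\phi_\tau$ preserves $W$ and is the identity outside $W$. By induction, the $i$-th iterate of this point lies in $W\cup f(W)\cup\dots\cup f^i(W)\subset K$ for $i\le n_0$. The orbit is therefore a periodic orbit of $f\phi_\tau$. Since $\tau_0$ was arbitrarily small, the theorem follows.
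\end{proof}

\end{document}
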